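# One half is optimal for constrained assortment optimization, via a polynomial-size quasi-random PCP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-hard to beat the factor 1/2 for cardinality-constrained assortment optimization under the Markov chain choice model. The same holds for joint assortment optimization and customization under a mixture of logit models. Both bounds match known algorithms. The lower bound also holds for capacitated Markov chain assortments with balanced market shares. The main tool is a quasi-random PCP of polynomial size; Khot's construction has subexponential size. As a further consequence, Densest $k$-Subgraph is NP-hard to approximate within every constant factor.

## 1. Introduction

El Housni, Feng and Topaloglu [1] study assortment optimization with balanced market shares. Under the multinomial logit (MNL) model, they reduce the balanced problem with constraints on the offered products to the ordinary constrained problem. They ask about richer choice models, such as the Markov chain model, and about cardinality or capacity constraints on each assortment. Deng, Li and Liu [2] have since treated cardinality constraints under MNL.

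Behind these questions lies a more basic one: how well can constrained assortment problems be approximated beyond MNL, even without balance? We answer it for the first two problems below and give a lower bound for the third. In each, products have fixed prices and the objective is expected revenue.

* **Markov chain assortment** [3, 4]. A customer starts at a random product and follows a Markov chain until she reaches an offered product, which she buys, or the no-purchase state. At most $K$ products may be offered.
* **Assortment with customization** [5]. The seller selects at most $K$ products, observes the customer's type $x$, and offers a subset $S$ of the selection. The customer buys $i\in S$ with probability $v_{ix}/(1+\sum_{j\in S}v_{jx})$.
* **Balanced capacitated Markov chain assortment.** The seller chooses a distribution over assortments in which every nonzero purchase probability is at least $\alpha$ times the largest. Products have sizes. A bound on total size applies either to each assortment or to the set of all products ever offered.

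**Theorem 1.** For every $\varepsilon>0$, it is NP-hard to approximate the optimal value of each of the following within a factor $1/2+\varepsilon$:

(a) Markov chain assortment, even with two prices and customers who visit at most two products;

(b) assortment with customization;

(c) balanced capacitated Markov chain assortment, for every $\alpha\in(0,1]$ and both forms of the constraint.

**Theorem 2.** Densest $k$-Subgraph (find $k$ vertices inducing the most edges) is NP-hard to approximate within every constant factor, even in simple bipartite graphs.

### Previous results

| Problem | Best algorithm | Previous NP-hardness | This paper |
|---|---|---|---|
| Markov chain assortment | $1/2-\varepsilon$ [4, 6] | APX-hard [4] | $1/2+\varepsilon$ |
| Assortment with customization | $1/2-\varepsilon$ [6]; randomized $1/2$ [7] | $1-1/e+\varepsilon$ [5] | $1/2+\varepsilon$ |

Udwani [6] proved a $1/2$ barrier for general submodular order functions in the value-oracle model. That barrier does not apply to explicitly given choice models. Part (c) contrasts with MNL, where [1] and [8] give an approximation scheme when the capacity constrains the set of products ever offered. We do not claim a matching algorithm for (c).

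Hardness of approximating Densest $k$-Subgraph was known under stronger assumptions: hardness of random 3SAT [9], subexponential hardness of NP [10], Small-Set Expansion [11], and the Exponential Time Hypothesis [12]. Recently Rashkovits [13] derived NP-hardness for *some* constant factor from statements in a 2026 OpenAI preprint on Sparsest Cut, and reported a result of the same type by Czupor. Theorem 2 covers every constant and does not use those works.

### The main tool

All our reductions are deterministic and run in polynomial time. They start from the NP-complete problem of deciding whether a system of quadratic equations over $\mathbb F_2$ is solvable (YES) or not (NO). A distribution is *explicit* if it is uniform on a given list of polynomial length, with repetitions allowed.

**Theorem 3 (quasi-random PCP).** For every $\rho>0$ there are arbitrarily large integers $D$ with the following property. For every $\varepsilon>0$, some reduction produces an explicit distribution of tuples $(x_1,\dots,x_D)\in\Omega^D$, whose coordinates all have the same law, such that:

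* **YES:** There are $f:\Omega\to\{\pm1\}$ and a sublist $\mathcal E$ of probability at least $2^{-\rho D}$ with $|\mathbb E f(x_i)|\le\varepsilon$ and $\mathbb E[f(x_i)\mid\mathcal E]\ge1/3$ for all $i$.
* **NO:** For all $f_1,\dots,f_D:\Omega\to[-1,1]$,
$$\Big|\mathbb E\prod_i f_i(x_i)-\prod_i\mathbb E f_i(x_i)\Big|\le\varepsilon .$$

Quasi-random PCPs were introduced by Khot [10] and developed by Khot and Saket [14]. Their reductions take time $2^{n^{c}}$, with $c>0$ arbitrarily small.

Section 2 derives Theorems 1 and 2. Sections 3 and 4 build three-term linear tests whose honest solution has bounded degree along an expanding family of subspaces. This yields linear relations among positions that are almost pairwise independent. Section 5 hides the tests among many such relations.

**Sources of ideas.** The rank gap in Lemma 5 is known [15]; we include a short proof. The use of algebraic curves to obtain many functions that are affine along expanding directions is due to Mao [16]; see also Golowich [17] for low-rank matrices in this setting. Lemma 6 iterates the majority argument of [20, 21]. The query pattern in Section 5 is modelled on the graph tests of [22, 23]. Combining direct sums with pairwise independence follows Chan [24].

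### Facts used without proof

We use Hoeffding's inequality and the following.

**Fact A** (algebraic-geometry codes [18, 19]). Fix a power of two $q\ge8$. Given $k$, one can construct in polynomial time a $k$-dimensional linear code over $\mathbb F_{q^2}$ of length at most $q^2k$ with this property: every nonzero vector in the span of the coordinatewise products of two codewords has at most a $4/(q-1)$ fraction of zeros.

Indeed, take the least $i\ge1$ with $q^i\ge k$. Level $i$ of the Garcia–Stichtenoth tower has genus at most $q^i$, a rational place $P_\infty$, and $(q-1)q^i$ further rational places. Evaluate a $k$-dimensional subspace of $\mathcal L(2q^iP_\infty)$ at those places. Products lie in $\mathcal L(4q^iP_\infty)$.

**Fact B** [20]. A map between finite $\mathbb F_2$-spaces that violates $f(x)+f(y)=f(x+y)$ with probability $\epsilon$ is $O(\epsilon)$-close to a linear map. The constant is absolute.

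**Fact C.** A nonzero function of degree at most $r$ on $\mathbb F_2^n$ is nonzero on at least a $2^{-r}$ fraction of points.

## 2. Theorem 3 implies Theorems 1 and 2

In a bipartite graph $(L,R,E)$, let $e(S,T)$ be the fraction of edges between $S\subseteq L$ and $T\subseteq R$. Put $\mu(T)=e(L,T)$.

**Lemma 4.** Let $1/\delta\ge3$ be an integer. There are a constant $\beta>0$ and a reduction producing a simple left-regular bipartite graph in which $\beta|L|$ is an integer, $|R|\le\delta\beta|L|$, and $\frac1{2|R|}\le\mu(x)\le\frac2{|R|}$ for all $x\in R$. Moreover:

* **YES:** Some $S,T$ satisfy $|S|=\beta|L|$, $\mu(T)\le\delta$ and $e(S,T)\ge(1-\delta)\beta$.
* **NO:** All $S,T$ satisfy
$$e(S,T)\le\frac{|S|}{|L|}\big(\mu(T)+\delta\big)+\delta\beta. \tag{1}$$

*Proof.* Choose $\ell$ with $e^{-\ell/200}\le\delta$. Apply Theorem 3 with $\rho=\delta^2/\ell$. Take $D$ so large that $\beta=2^{-\lceil\delta^2D\rceil}$ satisfies $e^{-2\delta^2D}\le\delta\beta/2$. Then take $\varepsilon\le1/10$ with $2^D\ell\varepsilon\le\delta\beta/2$.

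Draw $\ell$ independent tuples, and let $X_i\in\Omega^\ell$ collect their $i$th coordinates. The NO condition holds for $(X_1,\dots,X_D)$ with error $\ell\varepsilon$: replace the $\ell$ tuples, one at a time, by tuples with independent coordinates.

In the YES case, let $T_0\subseteq\Omega^\ell$ consist of the points on which $f$ averages at least $1/5$. Hoeffding's inequality gives
$$\Pr[X_i\in T_0]\le\delta,\qquad \Pr[X_i\in T_0\mid\mathcal E^\ell]\ge1-\delta.$$
Also $\Pr[\mathcal E^\ell]\ge\beta$.

Next we flatten the marginal. Suppose the list has length $N$ and the value $X$ occurs $n_X$ times in each coordinate. Replace $X_i$ by $(X_i,\ j_i\bmod n_{X_i})$, where the $j_i\in[N]$ are independent and uniform. There are now $N$ values, each of probability between $1/(2N)$ and $2/N$. The preceding properties are preserved.

Let $L$ be the resulting list, repeated often enough to meet the size conditions. Let $R$ consist of the pairs $(i,\text{value})$. Join each list entry to its $D$ coordinates.

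In the YES case, let $T$ consist of the vertices lying over $T_0$. Let $S$ consist of the $\beta|L|$ entries in $\mathcal E^\ell$ with the most neighbours in $T$.

In the NO case, fix $T$. For a random entry, consider the $D$ bits recording which neighbours lie in $T$. Each pattern has probability within $\ell\varepsilon$ of its probability under independent bits with the same means. So the fraction of entries with more than $(\mu(T)+\delta)D$ neighbours in $T$ is at most $e^{-2\delta^2D}+2^D\ell\varepsilon\le\delta\beta$. This gives (1). ∎

Inequality (1) also holds for fractional sets, by rounding $S$ and $T$ independently. Define
$$\Gamma(S,T)=1-\mu(T)+e(S,T)/\beta.$$
The YES pair has $\Gamma\ge2-2\delta$. In the NO case, (1) gives
$$\Gamma(S,T)\le1+4\delta\quad\text{whenever }|S|\le(1+\delta)\beta|L|. \tag{2}$$
In each proof below, we take $\delta$ sufficiently small.

**Proof of Theorem 1(a).** The products are the vertices. Those in $R$ have price $1$, and those in $L$ have price $1/\beta$. The customer starts at $x\in R$ with probability $\mu(x)$. If $x$ is not offered, she moves to a uniformly random neighbour. If that is not offered either, she leaves. Set $K=\beta|L|+|R|$.

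The assortment $S\cup(R\setminus T)$ earns exactly $\Gamma(S,T)$. So the optimum is at least $2-2\delta$ in the YES case and at most $1+4\delta$ in the NO case. ∎

**Proof of Theorem 1(b).** Type $x\in R$ has probability $\mu(x)$. One cheap product has price $1$ and weight $1/\delta$ for every type. Each vertex of $L$ is a product of price $1/(\delta\beta)$. Its weight is $\delta/\deg(x)$ for each adjacent type $x$, and zero for other types. Set $K=\beta|L|+1$.

Suppose $S\subseteq L$ is selected, and let $p_x$ be the fraction of neighbours of $x$ in $S$. Offering $S$ to $x$ earns $(p_x/\beta)/(1+\delta p_x)\ge(1-\delta)p_x/\beta$. Offering only the cheap product earns at least $1-\delta$. In the YES case, use the first offer on $T$ and the second elsewhere. This earns at least $(1-\delta)(2-2\delta)$.

Conversely, any offer to $x$ earns at most $(c+p_x/\beta)/(c+1)$ for some $c\in\{0,1/\delta\}$. This is at most $\max(1,p_x/\beta)$. So total revenue is at most $\Gamma(S,\{x:p_x>\beta\})$, and (2) applies. ∎

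**Proof of Theorem 1(c).** In the chain from (a), split each $x\in R$ into $\deg(x)$ copies of size $0$. Split each vertex of $L$ into $D$ copies of size $1$, where $D$ is the left degree. Split starting and transition probabilities equally among copies. The capacity is $\beta|E|$.

In the NO case, the fractional form of (2) bounds the revenue of every feasible assortment, and hence of every feasible distribution.

In the YES case, put $\eta=\sqrt\delta$. Offer each copy of each $x\notin T$ independently with probability $1-\eta$. It sells with probability $(1-\eta)/|E|$.

By Markov's inequality, at least a $1-\eta$ fraction of the vertices in $S$ have at least $(1-\eta)D$ neighbours in $T$. Each copy of such a vertex is visited with probability at least $(1-\eta)/|E|$. Offer it independently, with the probability that makes its sales exactly $(1-\eta)/|E|$. Offer nothing else.

All nonzero market shares are equal, and both forms of the capacity constraint hold. The revenue is at least $(1-\eta)(2-\delta-\eta)$. ∎

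**Proof of Theorem 2.** Replace each left vertex by $|R|$ copies, each right vertex by $\beta|L|/\delta$ copies, and each edge by a complete bipartite graph. Put $k=3\beta|L||R|$.

In the YES case $|T|\le2\delta|R|$. So the copies of $S\cup T$ number at most $k$, and they induce at least a $(1-\delta)\beta$ fraction of the edges.

In the NO case, any $k$ vertices define fractional sets with $|S|\le3\beta|L|$ and $\mu(T)\le6\delta$. By (1), they induce at most a $22\delta\beta$ fraction of the edges. ∎

## 3. Algebraic tools

### 3.1 A rank gap

**Lemma 5** (cf. [15]). For each fixed $j\ge1$, some reduction produces a linear space $W$ of square matrices over $\mathbb F_2$ with the following properties. In the YES case, $W$ contains a matrix of rank one. In the NO case, every nonzero matrix in $W$ has rank at least $2^{j-1}$.

*Proof.* Let $\mathcal P_d$ be the space of functions of degree at most $d$ in the variables. Call a linear functional $\Lambda$ on $\mathcal P_{2j}$ *admissible* if $\Lambda(qp)=0$ for every equation $q=0$ and every $p\in\mathcal P_{2j-2}$. Let $W$ consist of the matrices of the forms $(p,p')\mapsto\Lambda(pp')$ on $\mathcal P_j$, for admissible $\Lambda$. Evaluation at a solution gives rank one.

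Suppose there is no solution and $\Lambda\neq0$. We use induction on $j$, the case $j=1$ being trivial. For $j\ge2$, the functionals $\Lambda_{i,b}(p)=\Lambda((x_i+b)p)$ are admissible on $\mathcal P_{2j-2}$.

Suppose first that $\Lambda_{i,0}$ and $\Lambda_{i,1}$ are both nonzero for some $i$. The spaces $x_i\mathcal P_{j-1}$ and $(x_i+1)\mathcal P_{j-1}$ are orthogonal under the form. By induction the form has rank at least $2^{j-2}$ on each, and these ranks add.

Otherwise there is a point $a$ with $\Lambda_{i,a_i}=0$ for all $i$. Expanding in the variables $x_i+a_i$ gives $\Lambda(p)=p(a)\Lambda(1)$ on $\mathcal P_{2j-1}$. Some equation has $q(a)=1$, so $\Lambda(1)=\Lambda(q)=0$. Thus $\Lambda$ vanishes on $\mathcal P_{2j-1}$, and $\Lambda(x_I)=1$ for some monomial $x_I$ with $|I|=2j$. The rows $x_S$ and columns $x_{I\setminus S}$, for $j$-subsets $S\subseteq I$, form an identity matrix of order $\binom{2j}{j}\ge2^j$. ∎

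### 3.2 Low degree along expanding directions

A family $(V_d)$ of subspaces of a finite $\mathbb F_2$-space $Y$ is **$\lambda$-mixing** if every nonzero linear functional vanishes on $V_d$ for at most a $\lambda$ fraction of the indices $d$. Put
$$\mathcal T g(y)=\mathbb E_d\,\mathbb E_{v\in V_d}\,g(y+v).$$
The characters diagonalize $\mathcal T$, and its nontrivial eigenvalues lie in $[0,\lambda]$. Hence, if $g:Y\to[0,1]$ has mean at most $\epsilon$, then
$$\|\mathcal Tg\|_2^2\le\epsilon^2+\lambda^2\epsilon. \tag{3}$$

Let $F$ map $Y$ to an $\mathbb F_2$-space. For $h=(h_1,\dots,h_{r+1})$, write $h_I=\sum_{i\in I}h_i$ and
$$\Delta_hF(y)=\sum_{I\subseteq[r+1]}F(y+h_I).$$
We say $F$ has **degree at most $r$ along $V$** if $\Delta_hF=0$ for all $h\in V^{r+1}$. Equivalently, $F$ is a polynomial of degree at most $r$ on every coset of $V$. Degree bounds add under products.

**Lemma 6.** Let $N=2^{r+1}$, and let $(V_d)$ be $\lambda$-mixing with $\lambda\le1/(6N^2)$.

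(a) If $F\ne0$ has degree at most $r$ along every $V_d$, then $\Pr[F\neq0]\ge1/(2N^2)$.

(b) Suppose $\Pr_y[\Delta_hF(y)\ne0]\le\epsilon\le1/(36N^4)$ for every $d$ and every $h\in V_d^{r+1}$. Then $F$ is $4\epsilon$-close to a function of degree at most $r$ along every $V_d$.

*Proof.* A *random* $h$ is obtained by choosing $d$ and then $h\in V_d^{r+1}$ uniformly. For $I\ne\emptyset$, the vector $h_I$ is uniform in $V_d$.

(a) Let $g$ be the indicator of the support of $F$, and let $\sigma>0$ be its mean. If $F(y)\ne0$, then for every $h$ some $F(y+h_I)$ with $I\ne\emptyset$ is nonzero. So $g\le N\mathcal Tg$. By (3), $\sigma\le N^2(\sigma^2+\lambda^2\sigma)$, which gives the claim.

(b) Call $\sum_{I\ne\emptyset}F(y+h_I)=F(y)+\Delta_hF(y)$ the *vote* of $h$ at $y$. Let $F'(y)$ be a most likely vote. The function $b(y)=\Pr_h[\Delta_hF(y)\ne0]$ has mean at most $\epsilon$. If $F'(y)\ne F(y)$ then $b(y)\ge1/2$. So $F'$ is $2\epsilon$-close to $F$.

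Since $\Delta_h$ and $\Delta_{h'}$ commute,
$$\Delta_hF(y)+\Delta_{h'}F(y)=\sum_{I\neq\emptyset}\Delta_hF(y+h'_I)+\sum_{I\ne\emptyset}\Delta_{h'}F(y+h_I).$$
Two independent votes at $y$ therefore differ with probability at most $2N\mathcal Tb(y)$. A single vote differs from $F'(y)$ with at most the same probability.

Now fix any $d'$ and $h'\in V_{d'}^{r+1}$, and let $b'$ be the indicator of $\Delta_{h'}F\ne0$. Suppose $\Delta_{h'}F'(y)\ne0$. Then, for every $h$, either its vote at some $y+h'_I$ differs from $F'$, or $b'(y+h_I)=1$ for some $I\ne\emptyset$. Thus
$$\mathbf 1[\Delta_{h'}F'(y)\ne0]\le2N\sum_I\mathcal Tb(y+h'_I)+N\mathcal Tb'(y).$$
Taking $L^2$ norms and using (3),
$$\Pr[\Delta_{h'}F'\ne0]\le9N^4(\epsilon+\lambda^2)\epsilon\le\epsilon/2.$$
So $F'$ satisfies the hypothesis with $\epsilon/2$. Iterate until the bound is below $1/|Y|$, when all the differences vanish. The total distance moved is at most $4\epsilon$. ∎

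### 3.3 Determinants

**Lemma 7.** Fix $\lambda>0$. There is a constant $Q$ such that, given $k$, one can construct the following in time $2^{O(k)}$:

* an $\mathbb F_2$-space $U$ of dimension $O(k)$;
* a $\lambda$-mixing family of $O(k)$ subspaces $V_d\subseteq U$, each of size at most $Q$;
* vectors $s_1,\dots,s_k\in\bigcup_dV_d$;
* functions $\phi_S:U\to\mathbb F_2$ and $\phi'_S:U\times U\to\mathbb F_2$, for $S\subseteq[k]$.

They have these properties.

(i) Both $\phi_S(x)$ and $\phi'_S(x,h)$ have degree at most $1$ in $x$ along every $V_d$. The function $\phi'_S$ is linear in $h$, and $\phi_S(x+v)=\phi_S(x)+\phi'_S(x,v)$ for $v\in\bigcup_dV_d$.

(ii) $\phi_\emptyset=1$. The difference $\phi_S(x+s_j)+\phi_S(x)$ equals $\phi_{S\setminus\{j\}}(x)$ if $j\in S$, and is zero otherwise.

*Proof.* Use Fact A with $4/(q-1)\le\lambda$, and put $Q=q^2$. Let $g_d\in\mathbb F_Q^k$ be the columns of a generator matrix, arranged so that $g_1,\dots,g_k$ are the unit vectors. Define spaces of $k\times k$ matrices by
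$$V_d=\mathbb F_Q\,g_dg_d^{\mathsf T},\qquad U=\sum_dV_d,$$
and put $s_j=g_jg_j^{\mathsf T}$. There are $O(k)$ columns, so $\dim U=O(k)$.

A nonzero $\mathbb F_2$-linear functional on $U$ has the form $\operatorname{Tr}\circ\,\xi$, with $\xi\ne0$ linear over $\mathbb F_Q$. It vanishes on $V_d$ exactly when $\xi(g_dg_d^{\mathsf T})=0$. The vector $(\xi(g_dg_d^{\mathsf T}))_d$ is a nonzero combination of products of two codewords. So the family is $\lambda$-mixing.

Fix an $\mathbb F_2$-linear map $\omega:\mathbb F_Q\to\mathbb F_2$ with $\omega(1)=1$. Let $x_S$ be the principal submatrix of $x$ on $S$, and set
$$\phi_S(x)=\omega(\det x_S),\qquad \phi'_S(x,h)=\omega\Big(\sum_{i,j\in S}h_{ij}\operatorname{cof}_{ij}(x_S)\Big).$$
Every minor is affine along a rank-one direction, and the cofactors give the slope of the determinant. This proves (i). Adding $s_j$ changes only the entry $(j,j)$, by $1$. This proves (ii). ∎

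Let $k\ge2$ be even. For a binary matrix $A$ indexed by the $(k/2)$-subsets of $[k]$, define $M_A:U^2\to\mathbb F_2$ by
$$M_A(x,x')=\sum_{S,S'}A_{SS'}\,\phi_S(x)\phi_{S'}(x').$$

**Lemma 8.** $\big|\mathbb E(-1)^{M_A}-2^{-\operatorname{rank}A}\big|\le4\lambda$.

*Proof.* Let $g$ be a nontrivial combination of the $\phi_S$ with $|S|=k/2$. If $\phi_S$ occurs in $g$, differencing along all $s_j$ with $j\in S$ turns $g$ into $1$. So $g$ is not constant, and $m=\mathbb E(-1)^g$ satisfies $|m|<1$.

On each coset of each $V_d$, the mean of $(-1)^g$ is $0$ or $\pm1$, so its absolute value equals its square. Hence
$$|m|\le\langle(-1)^g,\mathcal T(-1)^g\rangle\le m^2+\lambda(1-m^2).$$
Subtracting $m^2$ and dividing by $1-|m|$ gives $|m|\le2\lambda$.

Write $M_A=\sum_{i=1}^{\operatorname{rank}A}g_i(x)g_i'(x')$, where the $g_i$ are linearly independent combinations of the $\phi_S$, and so are the $g'_i$. The mean of $(-1)^{M_A}$ over $x'$ is $1$ if all $g_i(x)=0$. Otherwise it has absolute value at most $2\lambda$. By Fourier expansion, the probability that all $g_i(x)=0$ is within $2\lambda$ of $2^{-\operatorname{rank}A}$. ∎

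## 4. A system of three-term tests

**Proposition 9.** For every $0<\lambda\le2^{-26}$ there are a constant $C$ and a reduction producing:

* a set $\mathcal A$ of *atoms*, with a distinguished atom $\bot$;
* an $\mathbb F_2$-space $Z$ of polynomial size, a $\lambda$-mixing family $(Z_d)$, and a map $\pi:Z\to\mathcal A$, such that the law $\nu$ of $\pi(z)$ for uniform $z$ has $\nu(\bot)\ge3/4$;
* an explicit distribution $\nu_0\le64\nu$ on atoms;
* an explicit distribution of *tests* $(a_1,a_2,a_3)\in\mathcal A^3$, in which each $a_i$ has law at most $256\nu$.

A *labeling* is a map $w:\mathcal A\to\mathbb F_2$ with $w(\bot)=0$. Put
$$\operatorname{rej}(w)=\Pr[w(a_1)+w(a_2)+w(a_3)\ne0],\qquad \operatorname{bias}(w)=\mathbb E_{\nu_0}(-1)^w.$$

* **YES:** Some labeling $w$ has $\operatorname{rej}(w)=0$ and $1/3\le\operatorname{bias}(w)\le2/3$, and $w\circ\pi$ has degree at most $17$ along every $Z_d$.
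* **NO:** For every labeling $w$ there is a labeling $w^\circ$ with $\nu(w\ne w^\circ)\le C\operatorname{rej}(w)$, such that either $w^\circ=0$ or $|\operatorname{bias}(w^\circ)|\le5\lambda$.

It is essential that the degree bound does not depend on $\lambda$.

### 4.1 Testing a small matrix

**Lemma 10.** Let $\Sigma$ be a space of binary $b_1\times b_2$ matrices defined by $b_0$ linear equations. There are eight tables of bits, each indexed by at most five binary vectors of lengths among $b_0,b_1,b_2$, and a random homogeneous linear test reading at most three entries, with the following properties.

1. Each $B\in\Sigma$ has an *encoding* that always passes. Its tables are multilinear forms whose coefficients are linear in $B$. The first table is $J(c,p)=c^{\mathsf T}Bp$.
2. Tables rejected with probability $\epsilon$ are all $O(\epsilon)$-close to the encoding of a single $B\in\Sigma$. The constant is absolute.
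3. Each query has density at most $4$ relative to the uniform distribution on its table.

*Proof.* Write the equations as $\sum_{i,j}K_{lij}B_{ij}=0$, and let $K(u,c,p)=\sum K_{lij}u_lc_ip_j$. Let $\sigma$ be the shift $(c_1,\dots,c_b)\mapsto(c_2,\dots,c_b,0)$, and let $e$ denote a last unit vector. Consider the identities
$$\begin{aligned}
P(u,c,c',p,p')&=K(u,c',p')\,J(c,p),\\
N(u,c,c',p,p')&=P(u,c,c',p,p')+N(u,\sigma c,\sigma c',p,p'),\\
N'(u,c,c',p,p')&=N(u,c,c',p,p')+N'(u,c,c',\sigma p,\sigma p'),\\
E_1(u,c',p,p')&=N'(u,c,c',p,p')+N'(u,c+e,c',p,p').
\end{aligned}$$
Add three more identities like the last, defining $E_2,E_3,E_4$ by eliminating $c',p,p'$ in turn. Add $E_4(u)=0$, and additivity of each table in each argument. The test checks a random one of these identities at uniformly random arguments. Property 3 holds because the image of $\sigma$ has index two.

Suppose the tables are multilinear and $J$ has matrix $B$. In terms of coefficients, the second identity reads
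$$N_{l,i,i',j,j'}=P_{l,i,i',j,j'}+N_{l,i-1,i'-1,j,j'},$$
where entries with an index $0$ vanish. The third identity is the same recurrence in $j,j'$. So the defining identities determine all tables uniquely and linearly from $B$. The $l$th coefficient of $E_4$ is
$$N'_{l,b_1,b_1,b_2,b_2}=\sum_{i,j}K_{lij}B_{ij}.$$
Thus $E_4=0$ exactly when $B\in\Sigma$. This proves property 1.

For property 2, we may assume that $\epsilon$ is below a small absolute constant. Each table is $O(\epsilon)$-close to a multilinear form, by induction on its number of arguments. Indeed, for each value $x$ of the first argument, decode the rest of the table to a multilinear form $f_x$. Fact C and additivity in the first argument give $f_x+f_{x'}=f_{x+x'}$ with probability $1-O(\epsilon)$. Now apply Fact B to $x\mapsto f_x$.

The decoded forms satisfy each identity with probability $1-O(\epsilon)$. Each identity has degree at most five, so by Fact C it holds everywhere. The forms are therefore an encoding. ∎

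### 4.2 The construction

Take $W$ from Lemma 5, with $2^{-2^{j-1}}\le\lambda$. Choose an even $k$, logarithmic in the input size, such that $\binom k{k/2}$ is at least the order of the matrices. Pad the matrices with zeros. Let $\Pi$ be a linear projection from all matrices of this order onto $W$.

Take $U$ and $(V_d)$ from Lemma 7. Let $Y=U^6$, and write $y=(y_1,y_2,y_3)$ with $y_i\in U^2$. A **$d$-step** is a vector of $Y$ that lies in $V_d$ in one of the six factors and is zero in the others. A *random step* is obtained by choosing $d$, the factor, and the element of $V_d$ uniformly.

Let $t_1,\dots,t_{2k}\in U^2$ be $(s_1,0),\dots,(s_k,0),(0,s_1),\dots,(0,s_k)$. Put $\tau_j=(0,t_j,t_j)\in Y$, and define
$$\partial_jF(y)=F(y_1,y_2+t_j,y_3)+F(y_1,y_2,y_3+t_j).$$
This is the sum of a difference in $y_2$ and a difference in $y_3$. With $E_{S,S'}$ denoting matrix units, define
$$\kappa(y_1,y_3)=\sum_{S,S'}M_{\Pi E_{S,S'}}(y_1)\,M_{E_{S^c,S'^c}}(y_3).$$
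Each function $\kappa(\cdot,y_3)$ equals $M_A$ for some $A\in W$. Moreover,
$$\partial_{2k}\cdots\partial_1\big[\kappa(y_1,y_3)M_A(y_2)\big]=M_{\Pi A}(y_1). \tag{4}$$

To see (4), let $x,x'$ be the first halves of $y_2,y_3$, and let $|S|=|S'|=k/2$. Apply $\partial_1,\dots,\partial_k$ to $\phi_S(x)\phi_{S'}(x')$ and expand. By Lemma 7(ii), a term survives only if the set $I$ of differences acting on $x$ satisfies $I\subseteq S$ and $I^c\subseteq S'$. So the result is $1$ if $S'=S^c$, and $0$ otherwise. The second halves behave in the same way.

Put $b_1=2k+1$ and $b_2=\dim Y+1$. View a $b_1\times b_2$ matrix $B$ as the affine map $B[h]=B\binom h1$ on $Y$, with output coordinates numbered $0,\dots,2k$. Let $\Sigma$ be the space defined by
$$B[0]_j=B[\tau_j]_{j-1}+B[0]_{j-1}\qquad(1\le j\le2k). \tag{5}$$

There are ten tables:

* a table $M$ on $U^2$;
* a table $G(y;c)$ on $Y\times\mathbb F_2^{b_1}$;
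* the eight tables of Lemma 10 for $\Sigma$, each with an additional index $y\in Y$.

The atoms are the positions of these tables, together with $\bot$. All indices have $O(k)$ bits, so there are polynomially many atoms.

Choose $y,c,p$ uniformly and a random step $v$. Perform one of the following four tests at random.

* **(T0)** The test of Lemma 10 at $y$.
* **(T1)** $J(y;c,p)+J(y;c,p+(v,1))=G(y+v;c)$.
* **(T2)** $G(y;c)+G(y;c+e_0)=\kappa(y_1,y_3)M(y_2)$.
* **(T3)** $G(y;c)+G(y;c+e_{2k})=M(y_1)$.

Here $e_0,e_{2k}$ are unit vectors. A missing term, or a term with coefficient zero, is represented by $\bot$.

Let $Z=Y\times\mathbb F_2^b$ with $b=O(k)$ large enough, and let $Z_d=V_d^6\times\mathbb F_2^b$. This family is $\lambda$-mixing. The map $\pi$ uses six of the $b$ bits as a selector. Ten patterns select the ten tables, and the other 54 give $\bot$. The position in the selected table is read from $y$ and the remaining bits, using $y_1$ for $M$.

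Let $\nu_0$ be uniform on the positions of $M$. Each table has $\nu$-mass $1/64$, spread uniformly, so the density bounds in Proposition 9 hold.

### 4.3 The YES case

Let $A\in W$ have rank one. Put $F_0=\kappa(y_1,y_3)M_A(y_2)$ and $F_j=\partial_jF_{j-1}$. By (4), $F_{2k}(y)=M_A(y_1)$.

Each $F_j$ is a sum of products of six functions $\phi_S$, one for each factor of $Y$. Apply the product rule to these expressions, using $\phi'_S$ as the derivative of $\phi_S$. This gives $\nabla F(y,h)$, linear in $h$. Define
$$B(y)[h]=F(y)+\nabla F(y,h).$$
By Lemma 7(i), $B(y)[v]=F(y+v)$ for every step $v$, and $B$ has degree at most six along every $V_d^6$. Since $\tau_j$ is the sum of the two steps used by $\partial_j$, the matrix $B(y)$ satisfies (5).

Set $M=M_A$ and $G(y;c)=c\cdot F(y)$, and encode each $B(y)$ by Lemma 10. All tests pass. By Lemma 8, the bias is within $4\lambda$ of $1/2$. Along $Z_d$, the degree is at most $6$ from $y$, plus $5$ from the other indices, plus $6$ from the selector.

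### 4.4 The NO case

Let $\epsilon=\operatorname{rej}(w)$. Implicit constants may depend on $\lambda$ but not on the instance. We may assume that $\epsilon$ is below a small constant, since otherwise $w^\circ=0$ works for large $C$.

**Step 1: local decoding.** Apply Lemma 10 at each $y$. This gives $B:Y\to\Sigma$ whose encodings are $O(\epsilon)$-close to the eight tables. Put $F(y)=B(y)[0]$.

A random step is zero with probability at least $1/Q$. So (T1) shows that $G$ is $O(\epsilon)$-close to $c\cdot F(y)$. Using (T1) again,
$$\Pr_{y,v}\big[B(y)[v]\ne F(y+v)\big]=O(\epsilon). \tag{6}$$
By Markov's inequality, at least half the indices $d$ are *good*, meaning that the bound in (6) holds over $y$ for each fixed $d$-step $v$. Call these steps good. The good indices give a $2\lambda$-mixing family. In particular, the good $V_d$ span $U$. Lemma 6 applies to the good $V_d^6$ for all $r\le10$.

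**Step 2: exact low degree.** Fix a good $d$. Cosets of $V_d^6$ have constant size. So on all but an $O(\epsilon)$ fraction of them, $B(y)[v]=F(y+v)$ holds for every point $y$ and every $d$-step $v$. On such a coset $F$ is affine in each of the six factors, and so has degree at most six.

Fix $h\in(V_d^6)^7$. By the preceding paragraph and (6),
$$(\Delta_hB(y))[v]=\Delta_hF(y+v)=0$$
with probability $1-O(\epsilon)$ over $y$ and a random step $v$. By mixing, a nonzero affine map is nonzero at a random step with probability at least $(1-\lambda)/12$. Hence $\Pr_y[\Delta_hB(y)\ne0]=O(\epsilon)$.

Lemma 6(b) gives $B^*:Y\to\Sigma$ that is $O(\epsilon)$-close to $B$ and has degree at most six along every good $V_d^6$. Put $F^*(y)=B^*(y)[0]$. By Lemma 6(a),
$$B^*(y)[v]=F^*(y+v)\quad\text{for all }y\text{ and all good steps }v. \tag{7}$$

**Step 3: membership in $W$.** By (T3), we can fix $y_2^\circ,y_3^\circ$ so that $M^*=F^*_{2k}(\cdot,y_2^\circ,y_3^\circ)$ is $O(\epsilon)$-close to $M$. By (T2),
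$$F_0^*(y)=\kappa(y_1,y_3)M^*(y_2) \tag{8}$$
with probability $1-O(\epsilon)$. Both sides have degree at most ten along every good $V_d^6$. By Lemma 6(a), (8) holds everywhere.

Write $\tau_j$ as a sum of good steps $v$ that do not move $y_1$. By (5) and (7),
$$F_j^*(y)=\sum_v\big(F^*_{j-1}(y+v)+F^*_{j-1}(y)\big).$$
Thus $F^*_{2k}$ is a sum of translates of $F_0^*$, none of which moves $y_1$. By (8), $M^*$ is a linear combination of the functions $\kappa(\cdot,y_3)$. So $M^*=M_A$ for some $A\in W$.

If $A\ne0$, obtain $w^\circ$ from $w$ by replacing $M$ with $M_A$. Lemmas 5 and 8 give $|\operatorname{bias}(w^\circ)|\le5\lambda$.

If $A=0$, then $F^*_0=0$, and hence $F^*=0$. The good steps include zero and span $Y$, so (7) gives $B^*=0$. All ten tables are then $O(\epsilon)$-close to zero, and we take $w^\circ=0$.

This proves Proposition 9. ∎

## 5. Proof of Theorem 3

### 5.1 The queries

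Start with Proposition 9, for a $\lambda$ to be chosen at the end.

A **block** is a map $\theta:\mathbb F_2^2\to\mathcal A$ with $\theta(0)=\bot$. Identify a test with the block that takes its three atoms at the three nonzero points. A labeling $w$ passes the test exactly when $w\circ\theta$ is linear.

We first arrange that $\theta(u)$ has law exactly $\nu$ for a random block $\theta$ and uniform $u$. Let $\nu'\le256\nu$ be its current law. Use the following mixture:

* an original test, with probability $1/512$;
* the test $(a,a,\bot)$, with probability $2(\nu(a)-\nu'(a)/512)$, for each $a\ne\bot$;
* the test $(\bot,\bot,\bot)$, with the remaining probability.

This is a valid explicit distribution because $\nu(\bot)\ge3/4$. Every labeling passes the added tests, so only the constant $C$ changes.

Index the queries by $i\in[s]^{18}$, so that $D=s^{18}$. A *line* means an axis-parallel line of this grid. Let $H\subseteq\mathbb F_2^D$ be spanned by the indicators of lines. Then $\dim H\le18D/s$. Take any $s\ge2$ large enough that $\dim H+1\le\rho D$.

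We will choose constants $m_0\le m_1\le\dots\le m_q=t$. Let $\Omega$ be the set of **multisets** of $t+1$ atoms. Functions on $\Omega$ are then symmetric functions of $t+1$ atoms. Sample the queries as follows.

1. **Scale.** Choose $l\in[q]$ uniformly, and put $m=m_l$.
2. **Blocks.** Draw independent blocks $\theta_1,\dots,\theta_m$, and write $\theta(u)=(\theta_1(u_1),\dots,\theta_m(u_m))$. Give each line an independent uniform vector in $(\mathbb F_2^2)^m$. Let $u^i$ be the sum of the vectors of the lines through $i$.
3. **Background.** Perform $t-m$ independent rounds. In each, choose uniformly an index $d$, a point $z\in Z$, and vectors $h_{j,c}\in Z_d$ for $j\in[18]$ and $c\in[s]$. Give query $i$ the atom $\pi(z+\sum_jh_{j,i_j})$. Let $X_i$ be the list of atoms it receives.
4. **Noise.** Draw independent atoms $a_i\sim\nu_0$.

The query $x_i$ is the multiset formed by $a_i$, $\theta(u^i)$ and $X_i$. At every scale, it consists of one $\nu_0$-atom and $t$ $\nu$-atoms, all independent. The distribution is explicit, since it uses a constant number of samples from explicit distributions.

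In one background round, the points of $Z$ used by two distinct queries have the form $z',z'+v$, with $z'$ uniform and $v$ uniform in a random $Z_d$. By mixing, their atoms $a,a'$ satisfy
$$|\operatorname{Cov}(g(a),g'(a'))|\le\lambda\|g\|_{L^2(\nu)}\|g'\|_{L^2(\nu)} \tag{9}$$
for all real functions $g,g'$.

### 5.2 The YES case

Let $w$ be the labeling from Proposition 9, and put $f(x)=(-1)^{\sum_{a\in x}w(a)}$. Let $\zeta_i$ be the sum of $w$ over the non-noise atoms of $x_i$.

Each background round contributes an element of $H$ to $\zeta$. Indeed, the degree bound gives
$$w\pi\Big(z+\sum_{j=1}^{18}h_{j,i_j}\Big)=\sum_{I\subsetneq[18]}w\pi\Big(z+\sum_{j\in I}h_{j,i_j}\Big),$$
and each term on the right is constant along all lines in some direction.

The map $u\mapsto\sum_jw(\theta_j(u_j))$ is linear. When it is nonzero, the blocks contribute a uniform element of $H$, so $\zeta$ is uniform on $H$. Since $\operatorname{bias}(w)\le2/3$, we have $\nu(w=1)\ge1/384$. The map is therefore zero with probability at most $(383/384)^{m_0}$. We require this to be at most $\min(\varepsilon,1/2)$.

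It follows that $|\mathbb Ef(x_i)|\le\varepsilon$. The event $\mathcal E=\{\zeta=0\}$ has probability at least $1/(2|H|)\ge2^{-\rho D}$. It is independent of the noise, so $\mathbb E[f(x_i)\mid\mathcal E]=\operatorname{bias}(w)\ge1/3$.

### 5.3 The NO case: removing the blocks

Assume the NO case from now on. For a real function $g$ on a finite $\mathbb F_2$-space, define
$$\operatorname{def}(g)=\sum_{\chi\ne\chi'}\hat g(\chi)^2\hat g(\chi')^2,$$
where $\chi,\chi'$ range over characters. For $\Psi:\mathcal A^{k+1}\to\mathbb R$, put $\Psi_\bot=\Psi(\bot,\dots,\bot)$ and
$$\mathcal N(\Psi)^4=\mathbb E_{\theta_1,\dots,\theta_k}\sum_{\chi\ne1}\Big(\mathbb E_{a\sim\nu_0,\,u}\,\Psi(a,\theta(u))\chi(u)\Big)^4.$$
In this section $k$ denotes a constant. The function $\mathcal N$ is a seminorm. Parseval, Jensen and $\nu_0\le64\nu$ give
$$\mathcal N(\Psi)^4\le64\,\|\Psi\|^4_{L^4(\nu^{k+1})}. \tag{10}$$

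**Lemma 11.** There is $C_k$, depending only on $k$ and $\lambda$, such that every symmetric $\Psi$ satisfies
$$\mathcal N(\Psi)^4\le8(5\lambda)^4\Psi_\bot^4+C_k\,\mathbb E_{\theta_0,\dots,\theta_k}\operatorname{def}(\Psi\circ\theta).$$

*Proof.* By changing sign, assume $\Psi_\bot\ge0$. Fix $\theta=(\theta_0,\dots,\theta_k)$. Let $\chi_\theta$ carry the largest squared Fourier coefficient of $\Psi\circ\theta$, and let $r$ be the sum of the other squared coefficients. Then $\operatorname{def}(\Psi\circ\theta)\ge r^2$.

The domain has $4^{k+1}$ points. So $\Psi\circ\theta$ is everywhere within $2^{k+1}\sqrt r$ of a multiple of $\chi_\theta$. Evaluating at zero, we obtain
$$\|\Psi\circ\theta-\Psi_\bot\chi_\theta\|_\infty\le\eta_\theta:=2^{k+2}\operatorname{def}(\Psi\circ\theta)^{1/4}.$$

Define a labeling by $w(a)=1$ exactly when $\Psi(a,\bot,\dots,\bot)<0$. For any labeling $w'$, put
$$\Psi_{w'}(a_0,\dots,a_k)=\Psi_\bot(-1)^{\sum_jw'(a_j)}.$$

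Suppose $\eta_\theta<\Psi_\bot$. Then the sign of $\Psi\circ\theta$ is $\chi_\theta$. Take $u$ supported on block $j$ and use symmetry. This gives $(-1)^{w(\theta_j(u_j))}=\chi_\theta(u)$. So $w$ passes every $\theta_j$, and $\Psi_w\circ\theta=\Psi_\bot\chi_\theta$.

Otherwise $\Psi_\bot\le\eta_\theta$. In both cases,
$$\|(\Psi-\Psi_w)\circ\theta\|_\infty\le3\eta_\theta,\qquad \Psi_\bot^4\,\mathbf 1[w\text{ fails }\theta_0]\le\eta_\theta^4.$$
Averaging gives $\|\Psi-\Psi_w\|_4^4\le81\,\mathbb E\eta_\theta^4$ and $\Psi_\bot^4\operatorname{rej}(w)\le\mathbb E\eta_\theta^4$. With $w^\circ$ from Proposition 9,
$$\|\Psi_w-\Psi_{w^\circ}\|_4^4\le16(k+1)\Psi_\bot^4\,\nu(w\ne w^\circ)\le16(k+1)C\,\mathbb E\eta_\theta^4.$$

Finally, $\mathcal N(\Psi_{w^\circ})\le5\lambda\Psi_\bot$. Indeed, if $w^\circ=0$ then $\Psi_{w^\circ}$ is constant. Otherwise the average over $a\sim\nu_0$ contributes the factor $\operatorname{bias}(w^\circ)$. The triangle inequality, (10), and $(x+y)^4\le8x^4+8y^4$ finish the proof. ∎

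We now choose the scales. Given $0<\gamma<1$ and $m_0$, put $q=\lceil1/\gamma\rceil$. Having chosen $m_{l-1}$, choose $k_l$ and then $m_l\ge k_l$ so that
$$\Pr[\operatorname{Bin}(k_l,1/8)<m_{l-1}]\le\gamma,\qquad \frac{C_{k_l}}{\lfloor(m_l+1)/(k_l+1)\rfloor}\le\gamma. \tag{11}$$
These constants do not depend on the instance.

For $f:\Omega\to[-1,1]$, let
$$g(a_1,\dots,a_t)=\mathbb E_{a\sim\nu_0}f(a,a_1,\dots,a_t).$$
Let $g_m$ be the $\nu$-average of $g$ over its first $m$ arguments. For $m=m_l$, blocks $\theta_1,\dots,\theta_m$, and $X\sim\nu^{t-m}$, put
$$h(u)=g(\theta(u),X)-g_m(X).$$

**Lemma 12.** $\displaystyle\mathbb E_{l,\theta,X}\sum_\chi\hat h(\chi)^4\le9\gamma+8(5\lambda)^4.$

*Proof.* Fix $l$, and write $k=k_l$ and $m=m_l$. We split the characters into two classes.

*Characters that are nontrivial on the first $k$ blocks.* Fix $X$ and add an independent block $\theta_0$. Put
$$\Phi(u_0,\dots,u_m)=f(\theta_0(u_0),\dots,\theta_m(u_m),X).$$
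For $I\subseteq\{0,\dots,m\}$, let $S_I$ be the sum of $\hat\Phi(\chi)^2\hat\Phi(\chi')^2$ over pairs of distinct characters that agree outside the blocks in $I$. Disjoint sets $I$ count disjoint sets of pairs. By Parseval, their values $S_I$ sum to at most one. By symmetry,
$$\mathbb E\,S_{\{0,\dots,k\}}\le\frac1{\lfloor(m+1)/(k+1)\rfloor}.$$

Fix $\theta_{k+1},\dots,\theta_m$. For each character $\psi$ of these blocks, define the symmetric function
$$\Psi^\psi(a_0,\dots,a_k)=\mathbb E_u\,f\big(a_0,\dots,a_k,\theta_{k+1}(u_{k+1}),\dots,\theta_m(u_m),X\big)\psi(u).$$
Parseval gives $\sum_\psi(\Psi^\psi_\bot)^4\le1$. By the definitions,
$$\sum_\psi\operatorname{def}\big(\Psi^\psi\circ(\theta_0,\dots,\theta_k)\big)=S_{\{0,\dots,k\}}.$$
The characters in this class contribute $\mathbb E\sum_\psi\mathcal N(\Psi^\psi)^4$. By Lemma 11 and (11), this is at most $8(5\lambda)^4+\gamma$.

*Characters that are trivial on the first $k$ blocks.* Let $\mathcal K$ be the positive semidefinite operator on $L^2(\nu)$ given by
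$$\langle\varphi,\mathcal K\varphi\rangle=\mathbb E_\theta\big(\mathbb E_u\varphi(\theta(u))\big)^2,$$
where $\theta$ is a single block. Restricting to $u'=0$, which has probability $1/4$, gives
$$\langle\varphi,(I-\mathcal K)\varphi\rangle=\tfrac12\mathbb E\big(\varphi(\theta(u))-\varphi(\theta(u'))\big)^2\ge\tfrac18\mathbb E_\nu(\varphi-\varphi(\bot))^2\ge\tfrac18\operatorname{Var}\varphi.$$
Thus $0\preceq\mathcal K\preceq\frac78I+\frac18\mathbb E_\nu$. Tensor powers preserve this order.

Put $n_j=\|g_j\|_2^2$, a nonincreasing sequence in $[0,1]$. Let $\mathcal K^{\otimes k}$ act on the first $k$ arguments. The expected sum of $\hat h(\chi)^2$ over this class equals
$$\langle g-g_m,\mathcal K^{\otimes k}(g-g_m)\rangle\le\mathbb E_{j\sim\operatorname{Bin}(k,1/8)}(n_j-n_m)\le n_{m_{l-1}}-n_{m_l}+\gamma.$$
The first inequality expands the tensor power and uses the symmetry of $g$. The second uses (11).

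The differences telescope, so the average over $l$ is at most $2\gamma$. Since $|\hat h|\le2$, the fourth powers contribute at most $8\gamma$. ∎

Now take $f_1,\dots,f_D:\Omega\to[-1,1]$, with associated functions $g^i$, $g^i_m$ and $h^i$. Averaging over the independent noise atoms gives
$$\mathbb E\prod_if_i(x_i)=\mathbb E\prod_ig^i(\theta(u^i),X_i).$$

Condition on the scale, the blocks and the background. Replace the factors by $g^i_m(X_i)$ one at a time. To bound the error at $i$, choose two lines through $i$, with vectors $u,u'$, and fix the vectors of all other lines. No other query lies on both lines. So the error has the form
$$\big|\mathbb E_{u,u'}\,h^i(u+u'+c)\,b(u)\,b'(u')\big|,\qquad |b|,|b'|\le1.$$
Fourier expansion and Cauchy–Schwarz bound this by $\max_\chi|\widehat{h^i}(\chi)|$. Lemma 12 therefore gives
$$\Big|\mathbb E\prod_if_i(x_i)-\mathbb E\prod_ig^i_m(X_i)\Big|\le D\big(9\gamma+8(5\lambda)^4\big)^{1/4}. \tag{12}$$

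### 5.4 The NO case: removing the background

**Lemma 13.** For each scale $m$,
$$\Big|\mathbb E\prod_ig^i_m(X_i)-\prod_i\mathbb Eg^i\Big|\le D4^D\big(\sqrt\lambda+m^{-1/2}\big).$$

*Proof.* Reveal the background rounds one at a time. For each $i$, the conditional expectation of $g^i$ is a martingale in $[-1,1]$, running from $\mathbb Eg^i$ to $g^i_m(X_i)$.

Fix a round and condition on the past. The increment $\xi_i$ is a mean-zero function of the new atom of query $i$, and $|\xi_i|\le2$. Let $\sigma_i^2$ be its conditional variance, and put $\sigma=\max_i\sigma_i$.

Given the past, $g^i$ is a symmetric function of more than $m$ independent atoms, with variance at most one. Its centred projections onto the individual atoms are orthogonal, and each has norm $\sigma_i$. Hence $\sigma\le m^{-1/2}$.

By (9), for distinct $i,j$,
$$|\mathbb E\xi_i\xi_j|\le\lambda\sigma^2,\qquad \mathbb E\xi_i^2\xi_j^2\le\sigma^4+4\lambda\sigma^2.$$
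Cauchy–Schwarz then gives, for distinct $i,j,j'$,
$$\mathbb E|\xi_i\xi_j\xi_{j'}|\le\sigma^2(\sigma+2\sqrt\lambda).$$

Expand the change in the product of the $D$ martingales. Terms with one increment have mean zero. For the other terms use the bounds above, bounding any further increments by $2$. The conditional expected change is at most $4^D\sigma^2(\sqrt\lambda+m^{-1/2})$ in absolute value.

For each $i$, the sum of $\mathbb E\sigma_i^2$ over all rounds is at most one. So the sum of $\mathbb E\sigma^2$ is at most $D$. ∎

Since $\mathbb Eg^i=\mathbb Ef_i(x_i)$, inequality (12) and Lemma 13 bound the error in the NO condition by
$$D\big(9\gamma+8(5\lambda)^4\big)^{1/4}+D4^D\big(\sqrt\lambda+m_0^{-1/2}\big).$$
The number $D$ was chosen independently of $\lambda$. Given $\varepsilon$, choose $\lambda$ and $\gamma$ small and $m_0$ large, so that this bound is at most $\varepsilon$ and the requirement of Section 5.2 holds. Then choose the scales by (11). All these parameters are constants, so the reduction runs in polynomial time.

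This proves Theorem 3, and with it Theorems 1 and 2. ∎
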